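\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Lemma}[theorem]{Lemma}
\newtheorem{Prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Zero-mode dominance and precise scaling of the structure functions in the Kraichnan model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The stationary correlation functions of a passive scalar $\theta$ in Kraichnan's random flow solve the equations
$$ M_NF_N=\sum_{i<j}\chi(x_i-x_j)F_{N-2}, $$
where $M_N$ is a degenerate elliptic operator and $\chi$ is the covariance of the source. Bernard, Gaw\k{e}dzki and Kupiainen conjectured that one homogeneous zero mode dominates the increments of $F_N$ at short distances. We prove this for every dimension $d\ge2$, every roughness exponent $\xi\in(0,2)$ and every even $N$. In particular,
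$$ \lim_{x\to0}|x|^{-\zeta_N}\,\E(\theta(x)-\theta(0))^N\ =\ K_N\ >\ 0 . $$
The dominant mode is real, isotropic and independent of $\chi$, and a gap separates its exponent $\zeta_N$ from those of all other modes. The proof continues a Mellin transform and uses Landau's theorem and a positivity property of the flow to identify its first pole.
\end{abstract}

\section{Introduction}

Fix $d\ge2$ and $0<\xi<2$, and put $\gamma:=2-\xi$. In the \emph{Kraichnan model} \cite{Kr}, a scalar field $\theta$ on $\R^d$ is transported by an incompressible Gaussian velocity field and fed by an independent Gaussian source, both white in time. The source has spatial covariance $\chi$. The velocity increments over a distance $x$ have covariance $2\dd(x)$, where
$$ \dd(x):=|x|^\xi\Big(\Big(1+\frac{\xi}{d-1}\Big)I-\frac{\xi}{d-1}\,\frac{x\otimes x}{|x|^2}\Big). $$
The relative motion of $N$ particles is generated by $-M_N$, where
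$$ M_N:=\sum_{1\le i<j\le N}\sum_{a,b}\dd^{ab}(x_i-x_j)\,\partial_{x_i^a}\partial_{x_j^b} $$
acts on translation invariant functions and is realized as a Friedrichs extension. At zero molecular diffusivity, the stationary correlation functions $F_N(x)=\E\,\theta(x_1)\cdots\theta(x_N)$ vanish for odd $N$. For even $N$ they are given by $F_0=1$ and
\begin{equation}\label{eq:hopf}
F_N=\int_0^\infty e^{-tM_N}G_N\,dt,\qquad G_N(x):=\sum_{i<j}\chi(x_i-x_j)\,F_{N-2}\big((x_k)_{k\ne i,j}\big),
\end{equation}
see \cite{BGK,Ha}. We take \eqref{eq:hopf} as the definition of the model.

The physical theory \cite{CFKL,GK,SS} explains the small scale behavior of the \emph{structure functions} $S_N(x):=\E(\theta(x)-\theta(0))^N$ by \emph{zero modes}. These are homogeneous functions of the particle positions which the flow conserves in mean. The theory rests on formal expansions in $\xi$, $1/d$ or $\gamma$. Bernard, Gaw\k{e}dzki and Kupiainen \cite[Section 3]{BGK} conjectured that zero mode dominance persists for all $\xi<2$. They also asked whether competing modes can cross and produce pairs of complex exponents. The dominance of one mode is called the scaling Ansatz in \cite{KM}.

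We prove the conjecture and show that the dominant mode never takes part in a crossing. For the structure functions the result reads
\begin{equation}\label{eq:main}
S_N(x)\ =\ K_N|x|^{\zeta_N}+O(|x|^{\zeta_N+\delta}),\qquad K_N>0,\quad\delta>0,
\end{equation}
where $\zeta_N$ does not depend on $\chi$. The case $N=2$, with $\zeta_2=\gamma$, is classical. For higher orders, the closest rigorous work is due to Hakulinen \cite{Ha}, who bounded the heat kernels of $M_N$ and the functions $F_N$ from above. The flow was constructed by Le Jan and Raimond \cite{LJR}, and second order statistics are studied in \cite{EX,Ro,DGP}; see \cite{Dr} for a recent survey. We know of no published proof of \eqref{eq:main} for any $N\ge4$ and any $\xi$.

The method comes from the work of Alsmeyer, Damek and Mentemeier \cite{ADM} on the smoothing transform, which in turn builds on \cite{BDGHU}. There a Mellin transform is written as $K(z)/(1-m(z))$ with $K$ holomorphic beyond the critical point. Landau's theorem then ties the abscissa of convergence to a real pole and controls the cancellation of that pole. Here the quotient becomes $K(z)(A-z)^{-1}$, where $A$ is the generator of the particle motion in similarity variables, up to sign. The positivity needed for Landau's theorem is not that of the heat kernel, which is lost when increments are taken. It is the positivity of even moments.

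A Mellin transform already appears in \cite{BGK}, where its meromorphy is taken for granted. We also borrow the use of similarity variables to obtain discrete spectrum \cite{GW}, cones of tensor powers \cite{PJ}, the arguments of Krein and Rutman \cite{KR}, and the idea of the support theorem \cite{SV}. A nonrigorous Perron--Frobenius description of the exponents is given in \cite{TM}.

Section \ref{sect:prelim} sets up the flow and the function spaces, and Section \ref{sect:results} contains the results. They are proved in Section \ref{sect:proof}, apart from two propositions which occupy Section \ref{sect:bounds}. The Appendix contains two approximation lemmata.

\section{Preliminaries}\label{sect:prelim}

\subsubsection*{Notations and assumptions}

Throughout, $N\ge2$ is even and
\begin{equation}\tag{A}\label{A}
\chi\in C_c^\infty(\R^d)\ \text{is real and nonzero, with }\widehat\chi\ge0 .
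\end{equation}
We do not assume that $\chi$ is radial. Constants $C$ may depend on $d,\xi,N,\chi$, and $\rho$ is a fixed bounded probability density with compact support. On $\R^{Nd}$ put
$$ \omega(x):=\exp\sum_{i=1}^N(1+|x_i|^2)^{\gamma/4},\qquad X:=L^1(\R^{Nd},\omega\,dx),\qquad\pair{m}{q}:=\int mq\,dx, $$
and write $\|\cdot\|$ for the norm of $X$. Let $X_0$ be the subspace of all $m\in X$ which are symmetric in $x_1,\dots,x_N$ and satisfy $\int m\,dx_i=0$ for each $i$. Every element of the dual $X_0^*$ is represented by a symmetric function $q$ with $|q|\le C\omega$.

Let $\cV$ be the space of bounded real functions on $\R^d$ with compact support and integral zero. Define
\begin{align*}
\cC&:=\text{the closed convex cone in $X_0$ generated by }\{\nu^{\otimes N}:\nu\in\cV\},\\
\cC^*&:=\{q\in X_0^*:\pair{m}{q}\ge0\text{ for all }m\in\cC\}.
\end{align*}
Since $N$ is even, $g^{\otimes N}\in\cC^*$ for $g\in\cV$. Moreover,
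\begin{equation}\label{eq:total}
\text{$\cC$ spans a dense subspace of $X_0$, and $\{g^{\otimes N}:g\in\cV\}$ separates its points.}
\end{equation}
Indeed, by polarization, both statements hold for the symmetric part of $X$ and the powers of all bounded compactly supported $h$. For the first one, apply the projection $h\mapsto h-\rho\int h$ in each variable. For the second, note that each such $h$ is a uniform limit of elements of $\cV$.

\subsubsection*{Increments and zero modes}

For $x,y\in\R^{Nd}$ and $I\subset\{1,\dots,N\}$, let $x^I$ arise from $x$ by replacing $x_i$ with $y_i$ for $i\in I$. Put
$$ \Delta f(x;y):=\sum_I(-1)^{|I|}f(x^I). $$
Thus $\Delta F_N(x;y)=\E\prod_i(\theta(x_i)-\theta(y_i))$ and $S_N(x)=\Delta F_N(x,\dots,x;0,\dots,0)$. The operation $\Delta$ removes exactly the \emph{reducible} functions, that is, sums of terms each of which is independent of some $x_i$. They are denoted by $[\dots]$ in \cite{BGK}.

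A \emph{zero mode of order $N$ and exponent $z\in\mathbb C$} is a nonzero, locally bounded, translation invariant function $Z=\Delta f$, with $f$ symmetric and locally integrable, such that
$$ Z(\lambda x;\lambda y)=\lambda^zZ(x;y)\quad\text{and}\quad e^{-tM_{2N}}Z=Z\qquad(\lambda,t>0). $$
Every symmetric, locally bounded, homogeneous and irreducible solution of $e^{-tM_N}f=f$ yields a zero mode $\Delta f$.

\begin{Lemma}\label{lem:delta}
Let $f$ be symmetric with $|f|\le C\omega$. The essential supremum of $|\Delta f|$ on a bounded set $B$ is at most $C_B\|f\|_{X_0^*}$. Conversely, if $\Delta f=0$, then $f$ vanishes on $X_0$.
\end{Lemma}

\begin{proof}
For $h\in L^1(B)$ we have $\int h\,\Delta f=\pair{m}{f}$, where $m$ is the symmetrization of an alternating sum of marginals of $h$. This $m$ annihilates reducible functions. Hence $m\in X_0$, and $\|m\|\le C_B\|h\|_{L^1}$. For the converse, use \eqref{eq:total} and $\pair{\nu^{\otimes N}}{f}=\int\nu^{\otimes N}(x)\rho^{\otimes N}(y)\Delta f(x;y)\,dx\,dy$.
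\end{proof}

\subsubsection*{The flow seen from a particle}

For $1<R\le\infty$ let
$$ \dd_R(x):=c\int_{1/R<|k|<R}(1-\cos k\cdot x)\Big(I-\frac{k\otimes k}{|k|^2}\Big)\frac{dk}{|k|^{d+\xi}}, $$
with $c$ such that $\dd_\infty=\dd$. For $R<\infty$, let $W^R(t,x)$ be the smooth, homogeneous, divergence free Brownian vector field with this spectral density. The field $W^R(t,x)-W^R(t,0)$ has covariance
$$ a_R(x,y)=\dd_R(x)+\dd_R(y)-\dd_R(x-y),\qquad|a_R(x,y)|\le C|x|^{\xi/2}|y|^{\xi/2}. $$
It generates a stochastic flow $\Psi^R_t$ of volume preserving diffeomorphisms \cite{Ku}. Its $N$-point motion has the generator
$$ \tfrac12\sum_{i,j}\nabla_i\cdot a_R(x_i,x_j)\nabla_j $$
and a symmetric Markov semigroup $P^R_t$ on $\R^{Nd}$. For $R=\infty$ this generator is $-M_{N+1}$, written in coordinates relative to an extra particle $x_0=0$. We put $P_t:=e^{-tM_{N+1}}$.

For a volume preserving map $\psi$ of $\R^d$, let $\psi_*$ denote composition with $\psi^{-1}$ in each variable. Then
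\begin{equation}\label{eq:mixture}
P^R_t\nu^{\otimes N}=\E\big((\Psi^R_t)_*\nu\big)^{\otimes N},\qquad(\Psi^R_t)_*\nu\in\cV\qquad(\nu\in\cV).
\end{equation}

\begin{Lemma}\label{lem:flow}
For each $s\in\R$ we have $P_t\omega^s\le e^{C_st}\omega^s$, and the same bound holds for $P^R_t$ uniformly in $R$. The semigroup $P_t$ is strongly continuous on $X$, it is the strong limit of $P^R_t$ on $X$, and it preserves $\cC$ and $X_0$.
\end{Lemma}

\begin{proof}
The first and second derivatives of $(1+|x|^2)^{\gamma/4}$ are $O((1+|x|)^{-\xi/2})$ and $O((1+|x|)^{-1-\xi/2})$. So the generator of $P^R_t$ maps $\omega^s$ to a function bounded by $C_s\omega^s$, and It\^o's formula gives the bound for $P^R_t$. By Lemma \ref{lem:core}, $P^R_t\to P_t$ strongly in $L^2$. The bound therefore passes to $P_t$ by Fatou's lemma.

For bounded $m$ with compact support, the case $s=2$ controls the tails. It upgrades the $L^2$-limits $P^R_tm\to P_tm$ and $P_tm\to m$ to limits in $X$. The case $s=1$ extends them to all of $X$. The last claim follows from \eqref{eq:mixture} and \eqref{eq:total}.
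\end{proof}

The following consistency properties are clear for $R<\infty$ and survive the limit. We have $P_t1=1$. On functions of fewer variables, $P_t$ acts as the semigroup of these variables. On translation invariant functions of polynomial growth it acts as $e^{-tM_N}$. In particular, $P_t\Delta f=\Delta P_tf$.

\begin{Lemma}\label{lem:two}
The function $q_0(x_1,x_2):=-|x_1-x_2|^\gamma$ satisfies $\pair{P_t\nu^{\otimes2}}{q_0}=\pair{\nu^{\otimes2}}{q_0}>0$ for $0\ne\nu\in\cV$.
\end{Lemma}

\begin{proof}
Positivity holds because $\pair{\nu^{\otimes2}}{q_0}=c'\int|\widehat\nu|^2|k|^{-d-\gamma}dk$ with $c'>0$. On radial functions, $M_2=-r^{1-d}\partial_rr^{d-1+\xi}\partial_r$, whence $M_2|x|^\gamma=-\gamma d$. Let $\eta$ be a smooth cutoff equal to $1$ near $0$. By Lemma \ref{lem:core}, $f_b(x):=|x|^\gamma\eta(x/b)$ lies in the domain of $M_2$. By scaling, $M_2f_b$ is bounded uniformly in $b$. Letting $b\to\infty$ in $e^{-tM_2}f_b=f_b-\int_0^te^{-sM_2}M_2f_b\,ds$ gives $P_tq_0=q_0-\gamma dt$. Finally, $\nu^{\otimes2}$ annihilates constants.
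\end{proof}

\subsubsection*{The heat kernel bound by Hakulinen}

The following result is our only analytic input about $M_N$.

\begin{theorem}[\cite{Ha}]\label{thm:Ha}
For every $n\ge2$, the symbol of $M_n$ on $\R^{(n-1)d}$ is positive definite wherever the $n$ points are distinct. The semigroup $e^{-tM_n}$ has a kernel bounded by $Ct^{-(n-1)d/\gamma}$.
\end{theorem}

Let $D_\lambda m(x):=\lambda^{-Nd}m(x/\lambda)$, so that $P_tD_\lambda=D_\lambda P_{t/\lambda^\gamma}$. Consequently
$$ T_\tau:=D_{e^{-\tau}}P_{e^{\gamma\tau}-1},\qquad\tau\ge0, $$
is a strongly continuous semigroup on $X$ which preserves $X_0$ and $\cC$. Denote its generator on $X_0$ by $-A$.

\begin{Lemma}\label{lem:compact}
For $\tau>0$ we have $|T_\tau m(x)|\le C_\tau\|m\|/\omega(e^\tau x)$, and $T_\tau$ is compact.
\end{Lemma}

\begin{proof}
The kernel $p_t$ of $P_t$ is bounded. By the semigroup property, the Cauchy--Schwarz inequality and Lemma \ref{lem:flow},
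$$ p_{2t}(x,y)\le C_t\big(P_t\omega^{-2}(x)\big)^{1/2}\big(P_t\omega^{2}(y)\big)^{1/2}\le C_t\,\omega(y)/\omega(x). $$
This gives the pointwise bound. Since $1/\omega(e^\tau\cdot)\in X$, the operator $T_\tau$ is weakly compact. By the Dunford--Pettis theorem, a product of two weakly compact operators on an $L^1$-space is compact. This applies to $T_\tau=T_{\tau/2}^2$.
\end{proof}

\subsubsection*{Existence of the correlation functions}

\begin{Lemma}\label{lem:F}
The integral \eqref{eq:hopf} converges absolutely and $F_N$ is bounded. For bounded, compactly supported $\nu,\nu_1,\dots,\nu_N$ and any such probability density $\rho'$,
\begin{align}
\pair{\nu_1\otimes\dots\otimes\nu_N}{F_N}^2&\le C\,\pair{\nu_1^{\otimes2}}{F_2}\prod_{i\ge2}\|\nu_i\|_{L^1}^2,\label{eq:CS}\\
\pair{(\rho'*\nu)^{\otimes N}}{F_N}&\le\pair{\nu^{\otimes N}}{F_N}.\label{eq:Jensen}
\end{align}
\end{Lemma}

\begin{proof}
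By induction, consistency and Theorem \ref{thm:Ha},
$$ P_t|G_N|\le C\|e^{-tM_2}|\chi|\|_\infty\le C\min(1,t^{-d/\gamma}), $$
which is integrable because $d>\gamma$.

Given $\Psi^R$, let $\theta^{R,T}$ be a centered Gaussian field with covariance $\int_0^T\chi(\Psi^R_tx-\Psi^R_ty)\,dt$. Apply Wick's formula, and use the Markov property at the earliest time occurring in a pairing. This shows that the correlation functions of $\theta^{R,T}$ are translation invariant and satisfy
$$ F^{R,T}_N=\int_0^TP^R_t\Big(\sum_{i<j}\chi(x_i-x_j)F^{R,T-t}_{N-2}\Big)dt. $$
By induction and Lemma \ref{lem:flow}, they converge weak$^*$ in $L^\infty$ as $R\to\infty$. By the bound above, the limits converge uniformly to $F_N$ as $T\to\infty$. So \eqref{eq:CS} and \eqref{eq:Jensen} follow from the inequalities of Cauchy--Schwarz and Jensen for $\theta^{R,T}$.
\end{proof}

\section{Main result}\label{sect:results}

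The theorem says that the source enters the leading short distance behavior only through one positive number.

\begin{theorem}\label{thm:main}
Let $d\ge2$, $0<\xi<2$ and let $N\ge2$ be even. There are numbers $\zeta_N,\delta>0$ and a real continuous zero mode $Z_N$ of order $N$ and exponent $\zeta_N$, all depending only on $d,\xi,N$, with the following properties.
\begin{itemize}
\item[(a)] For each $\chi$ satisfying \eqref{A}, $F_N$ has a continuous version and there is a constant $K_N>0$ such that, as $r\to0$,
$$ \Delta F_N(rx;ry)=K_N\,r^{\zeta_N}Z_N(x;y)+O(r^{\zeta_N+\delta}), $$
locally uniformly in $(x,y)$.
\item[(b)] $Z_N$ is invariant under $O(d)$, and $Z_N(e,\dots,e;0,\dots,0)=1$ for $|e|=1$. In particular, \eqref{eq:main} holds.
\item[(c)] Every zero mode of order $N$ either is a multiple of $Z_N$ or has an exponent $z$ with $\Re z\ge\zeta_N+\delta$.
\item[(d)] $\zeta_2=\gamma$, and $\zeta_{N-2}\le\zeta_N\le\zeta_{N-2}+\gamma$ for $N\ge4$.
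\end{itemize}
\end{theorem}

The same mode governs a scalar which decays freely.

\begin{Prop}\label{prop:decay}
Let $q\in\cC^*$ be a bounded, symmetric, translation invariant function with $\Delta q\ne0$, such as the $N$-point function of a nonconstant homogeneous random field with finite $N$th moment. For each $t>0$ there is $K_N(t)>0$ such that
$$ \Delta(e^{-tM_N}q)(rx;ry)=K_N(t)\,r^{\zeta_N}Z_N(x;y)+O(r^{\zeta_N+\delta})\quad\text{in }L^\infty_{\rm loc}. $$
\end{Prop}

Replacing $\chi$ by $\chi(\cdot/L)$ turns $F_N$ into $L^{N\gamma/2}F_N(\cdot/L)$. Part (a) then gives the leading term $K_NL^{N\gamma/2-\zeta_N}Z_N$ as $L\to\infty$, which is the form conjectured in \cite[(3.9)]{BGK}. Part (b) shows that isotropy is restored at small scales for every even order, even if the source is anisotropic.

Like the expansion in \cite{BGK}, our statements hold modulo reducible terms. We do not claim that $Z_N=\Delta f$ for a homogeneous $f$ annihilated by $M_N$ itself. Already $Z_2=\frac12\Delta q_0$, and $M_2q_0$ is a nonzero constant. Nor do we compute $\zeta_N$ or locate the subleading exponents.

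\section{Proof of the main theorem}\label{sect:proof}

Two classical facts about holomorphic functions will be needed. The first is Landau's theorem, the tool on which \cite{ADM,BDGHU} rely; see \cite[Theorem II.5b]{Wi}. With $r=e^{-\tau}$ it is a statement about Mellin transforms.

\begin{Lemma}\label{lem:Landau}
Let $f\ge0$ be continuous, and suppose that $\int_0^\infty e^{z\tau}f(\tau)\,d\tau$ has a finite abscissa of convergence $\sigma$. Then this function has no holomorphic extension to a neighborhood of the point $\sigma$.
\end{Lemma}

The second is the spectral theory of compact semigroups \cite[Theorem II.4.29, Corollary V.3.2]{EN}, which applies by Lemma \ref{lem:compact}.

\begin{Lemma}\label{lem:spectral}
On the complexification of $X_0$, the resolvent $(A-z)^{-1}$ is meromorphic in $\mathbb C$. Each half-plane $\Re z\le c$ contains finitely many poles, all of finite algebraic multiplicity. If $\Pi_c$ is the associated spectral projection, then $\|T_\tau(I-\Pi_c)\|\le Ce^{-c\tau}$.
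\end{Lemma}

The next two propositions are proved in Section \ref{sect:bounds}. The first will exclude any cancellation.

\begin{Prop}\label{prop:pos}
If $0\ne m\in\cC$ and $0\ne q\in\cC^*$, then $\pair{T_\tau m}{q}>0$ for all $\tau>0$.
\end{Prop}

The second concerns the source term. Define $g_\lambda\in X_0^*$ by $g_\lambda(m):=\pair{D_\lambda m}{G_N}$, and put
\begin{equation}\label{eq:K}
K(z):=\gamma\int_0^\infty\lambda^{\gamma-z-1}\,g_\lambda\circ T_1\,d\lambda .
\end{equation}
We say that $F_N$ \emph{has order $\beta$} if
$$ |\pair{D_\lambda m}{F_N}|\le C\lambda^\beta\|m\|\quad\text{and}\quad\pair{\nu^{\otimes N}}{F_N}>0 $$
for all $\lambda>0$, $m\in X_0$ and $0\ne\nu\in\cV$. By convention, $F_0=1$ has order $\zeta_0:=0$.

\begin{Prop}\label{prop:K}
If $F_{N-2}$ has order $\beta$, then $0\ne g_\lambda\in\cC^*$ for all $\lambda>0$, and
$$ \|g_\lambda\|\le C\lambda^{2+\beta},\qquad\|g_\lambda\circ T_1\|\le C\lambda^{-d}. $$
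Hence \eqref{eq:K} converges absolutely and is holomorphic for $\gamma-d<\Re z<\gamma+2+\beta$.
\end{Prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
There are five steps. The first three do not involve $\chi$.

\medskip
\textsc{Step 1. The abscissa of convergence is a pole.}
Let $0\ne\nu\in\cV$. Jensen's inequality in \eqref{eq:mixture}, followed by $R\to\infty$ and Lemma \ref{lem:two}, gives
\begin{equation}\label{eq:lower}
\pair{T_\tau\nu^{\otimes N}}{q_0^{\otimes N/2}}\ \ge\ e^{-N\gamma\tau/2}\pair{\nu^{\otimes2}}{q_0}^{N/2}\ >\ 0,
\end{equation}
with equality in the first relation if $N=2$. By Lemma \ref{lem:spectral}, the resolvent therefore has a pole. Let $\zeta=\zeta_N$ be the smallest real part of a pole. For $m\in\cC$, $q\in\cC^*$ and $\Re z<\zeta$,
\begin{equation}\label{eq:laplace}
\pair{(A-z)^{-1}m}{q}=\int_0^\infty e^{z\tau}\pair{T_\tau m}{q}\,d\tau,\qquad\pair{T_\tau m}{q}\ge0 .
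\end{equation}
Take a pole $z_0$ with $\Re z_0=\zeta$. By \eqref{eq:total}, we can choose $m$ and $q$ so that $z_0$ is also a pole of the left-hand side. The integral then has abscissa of convergence exactly $\zeta$. By Lemma \ref{lem:Landau}, the real point $\zeta$ is a pole of the resolvent.

\medskip
\textsc{Step 2. This pole is simple, and it is the only one on its line.}
Let $k$ be its order and $B:=\lim_{z\uparrow\zeta}(\zeta-z)^k(A-z)^{-1}$. Then $B\ne0$, $B\cC\subset\cC$ and $T_1B=e^{-\zeta}B$. By \eqref{eq:total}, there are $m\in\cC$ and $q\in\cC^*$ with $Bm\ne0$ and $B^*q\ne0$. Proposition \ref{prop:pos} yields
$$ \pair{B^2m}{q}=e^{\zeta}\pair{T_1Bm}{B^*q}>0. $$
Since $k\ge2$ would imply $B^2=0$, we have $k=1$. The modulus of \eqref{eq:laplace} is at most its value at $\Re z$. Together with \eqref{eq:total}, this shows that all poles on the line $\Re z=\zeta$ have order one.

Let $\Pi$ be the real spectral projection belonging to this line, and let $E$ be its finite dimensional range. On $E$, the operators $U_\tau:=e^{\zeta\tau}T_\tau$ extend to a diagonalizable group with eigenvalues of modulus one. Choose $\tau_j\to\infty$ with $U_{\tau_j}\to I$. For every $\sigma\in\R$,
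$$ U_\sigma\Pi=\lim_{j\to\infty}e^{\zeta(\sigma+\tau_j)}T_{\sigma+\tau_j} $$
preserves $\cC$. Thus $\Pi\cC=\cC\cap E$ is a closed convex cone, which by \eqref{eq:total} spans $E$ and contains no line.

Suppose that $\dim E\ge2$. Then this cone has a boundary point $m\ne0$, and a supporting functional $q\ne0$ on $E$ which vanishes at $m$. We have $0\ne U_{-1}m\in\cC$ and $0\ne q\circ\Pi\in\cC^*$, but $(q\circ\Pi)(T_1U_{-1}m)=0$. This contradicts Proposition \ref{prop:pos}. Hence $\dim E=1$.

Consequently there are $\mu\in\cC$, $\ell\in\cC^*$ and $\delta\in(0,2)$ such that $T_\tau\mu=e^{-\zeta\tau}\mu$, $\ell\circ T_\tau=e^{-\zeta\tau}\ell$ and
\begin{equation}\label{eq:PF}
T_\tau m=e^{-\zeta\tau}\ell(m)\,\mu+O\big(e^{-(\zeta+\delta)\tau}\|m\|\big),\qquad m\in X_0,\ \tau\ge0 .
\end{equation}
Proposition \ref{prop:pos} also gives
\begin{equation}\label{eq:strict}
\ell(m)>0\ \text{ for }0\ne m\in\cC,\qquad\pair{\mu}{q}>0\ \text{ for }0\ne q\in\cC^*.
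\end{equation}

\medskip
\textsc{Step 3. Location of the pole.}
The equality in \eqref{eq:lower} for $N=2$, together with \eqref{eq:PF} and \eqref{eq:strict}, gives $\zeta_2=\gamma$. For nonzero $\nu,g\in\cV$, the numbers $c_N(\tau):=\pair{T_\tau\nu^{\otimes N}}{g^{\otimes N}}$ are asymptotic to a positive multiple of $e^{-\zeta_N\tau}$. By \eqref{eq:mixture}, $c_N(\tau)=\lim_R\E Y_R^N$, where
$$ Y_R:=\int\nu(x)\,g\big(e^{-\tau}\Psi^R_{e^{\gamma\tau}-1}x\big)\,dx,\qquad|Y_R|\le\|\nu\|_{L^1}\|g\|_\infty. $$
H\"older's inequality and the last bound imply $c_{N-2}c_2\le c_N\le Cc_{N-2}$. This proves (d).

\medskip
\textsc{Step 4. The source does not cancel the pole.}
We argue by induction and assume that $F_{N-2}$ has order $\zeta_{N-2}$. Put $b:=\gamma+2+\zeta_{N-2}$. By Step 3, $\gamma-d<\zeta<\zeta+\delta<b$. So $K$ is holomorphic in a strip containing $[\zeta,\zeta+\delta]$.

In \eqref{eq:hopf} substitute $t=r^\gamma(e^{\gamma\tau}-1)$, for which $P_tD_r=D_{re^\tau}T_\tau$. We obtain
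\begin{equation}\label{eq:conv}
\pair{D_rm}{F_N}=\gamma\int_0^\infty(re^\tau)^\gamma\,g_{re^\tau}(T_\tau m)\,d\tau,\qquad m\in X_0 .
\end{equation}
By Fubini's theorem,
$$ \int_0^\infty r^{-z-1}\pair{D_rT_1m}{F_N}\,dr=K(z)(A-z)^{-1}m,\qquad\gamma-d<\Re z<\zeta . $$
The residue of the right-hand side at $\zeta$ is $-e^{-\zeta}K_N\ell(m)$, where
\begin{equation}\label{eq:KN}
K_N:=e^\zeta K(\zeta)\mu=\gamma\int_0^\infty\lambda^{\gamma-\zeta-1}g_\lambda(\mu)\,d\lambda .
\end{equation}
By Proposition \ref{prop:K} and \eqref{eq:strict}, the integrand is strictly positive. Thus $K_N>0$.

To pass from the pole to asymptotics, let $r\le1$. The range $\tau\le1$ contributes $O(r^b\|m\|)$ to \eqref{eq:conv}. The rest equals
$$ \gamma\int_{er}^\infty\lambda^{\gamma-1}\,(g_\lambda\circ T_1)\big(T_{\log(\lambda/(er))}m\big)\,d\lambda . $$
Insert \eqref{eq:PF}. The main term gives $(er)^\zeta\ell(m)\big(K(\zeta)\mu+O(r^{b-\zeta})\big)$. The remainder gives $O(r^{\zeta+\delta}\|m\|)$, because \eqref{eq:K} converges absolutely at $\zeta+\delta$. Hence
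\begin{equation}\label{eq:asymp}
\big\|F_N(r\,\cdot)-K_Nr^\zeta\ell\big\|_{X_0^*}\le Cr^{\zeta+\delta},\qquad r\le1 .
\end{equation}
Since $F_N$ is bounded, it follows that $|\pair{D_\lambda m}{F_N}|\le C\lambda^\zeta\|m\|$ for all $\lambda>0$. Also $\pair{\nu^{\otimes N}}{F_N}>0$ for $0\ne\nu\in\cV$, by \eqref{eq:conv} and Proposition \ref{prop:pos}. So $F_N$ has order $\zeta_N$, and the induction is complete.

\medskip
\textsc{Step 5. The zero mode.}
Let $\rho_\eps:=\eps^{-d}\rho(\cdot/\eps)$. Since $F_2$ is translation invariant and has order $\gamma$, the function $\nu_1=\rho_\eps*(\delta_x-\delta_{x'})$ satisfies $\pair{\nu_1^{\otimes2}}{F_2}\le C(|x-x'|+\eps)^\gamma$. Insert this in \eqref{eq:CS}, with translates of $\rho_\eps$ as the other factors. Changing one variable at a time and letting $\eps\to0$, we see that $F_N$ has a H\"older continuous version.

Represent $\ell$ by a symmetric function $f$ and put $Z_N:=\Delta f$. By \eqref{eq:asymp} and Lemma \ref{lem:delta}, the expansion in (a) holds in $L^\infty_{\rm loc}$. Thus $Z_N$ is the locally uniform limit of $K_N^{-1}r^{-\zeta}\Delta F_N(r\,\cdot)$. It is therefore continuous, translation invariant and homogeneous of degree $\zeta$, and (a) holds everywhere. Since $Z_N$ does not depend on $\chi$, choosing $\chi$ radial shows that it is invariant under $O(d)$.

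Homogeneity means $\ell\circ D_\lambda=\lambda^\zeta\ell$ for $\lambda\le1$. Combined with $\ell\circ T_\tau=e^{-\zeta\tau}\ell$, this gives $\ell\circ P_t=\ell$. Hence $e^{-tM_{2N}}Z_N=\Delta P_tf=Z_N$, and $Z_N$ is a zero mode.

Let $|e|=1$ and $\nu:=\rho*(\delta_e-\delta_0)$, a nonzero element of $\cV$. Apply \eqref{eq:Jensen} to $\rho_r$ and $\rho_\eps*(\delta_{re}-\delta_0)$, and let $\eps\to0$. This gives $S_N(re)\ge\pair{D_r\nu^{\otimes N}}{F_N}$. Letting $r\to0$, we find
$$ Z_N(e,\dots,e;0,\dots,0)\ge\ell(\nu^{\otimes N})>0. $$
After multiplying $\ell$ and dividing $\mu$ by the same positive constant, we obtain (b).

Finally, let $Z$ be any zero mode of order $N$ and exponent $z$. The function $h(x):=\int Z(x;y)\rho^{\otimes N}(y)\,dy$ is symmetric, grows polynomially and satisfies $\Delta h=Z$. By Lemma \ref{lem:delta}, it defines a nonzero functional on $X_0$ with $\pair{T_\tau m}{h}=e^{-z\tau}\pair{m}{h}$. If $\Re z<\zeta+\delta$, comparison with \eqref{eq:PF} forces $z=\zeta$ and $h=\pair{\mu}{h}\,\ell$ on $X_0$. This proves (c).
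\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:decay}]
Put $\lambda:=t^{1/\gamma}$ and $r=\lambda e^{-\tau}$. Then $P_tD_r=D_\lambda T_\tau P_1$. By \eqref{eq:PF} and $\ell\circ P_1=\ell$,
$$ \pair{D_rm}{P_tq}=(r/\lambda)^{\zeta}\,\ell(m)\,\pair{\mu}{q(\lambda\,\cdot)}+O(r^{\zeta+\delta}\|m\|). $$
Here $\pair{\mu}{q(\lambda\,\cdot)}>0$ by \eqref{eq:strict}. Now apply Lemma \ref{lem:delta}.
\end{proof}

\section{Strict positivity and bounds for $K(z)$}\label{sect:bounds}

Consider vector fields $u(s,x)$, $0\le s\le1$, which are piecewise constant in $s$ and such that each $u(s,\cdot)$ is smooth, compactly supported, divergence free and zero at the origin. We call the time one map of such a field \emph{attainable}. The next lemma says that a vanishing pairing still vanishes after any attainable rearrangement.

\begin{Lemma}\label{lem:control}
Let $m\in\cC$, $q\in\cC^*$, $t>0$ and $\pair{P_tm}{q}=0$. Then $\pair{\psi_*P_tm}{q}=0$ for every attainable $\psi$.
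\end{Lemma}

\begin{proof}
Let $u$ generate $\psi$, and let $u^R$ be its Fourier truncation to $1/R<|k|<R$. Then $u^R\to u$ uniformly. The squared Cameron--Martin norm of $u^R(s,\cdot)$ with respect to $W^R$ is a constant times $\int|\widehat{u^R}|^2|k|^{d+\xi}dk$, which is bounded in $R$ and $s$.

Fix $0<\eps<\min(t,1)$. For $j=0,1,2$, let $L_j$ be the Girsanov density under which $W^R$ acquires the drift $j\eps^{-1}u^R(s/\eps,\cdot)$ on $[0,\eps]$. Then $L_0=1$ and $L_1^2\le e^{C/\eps}L_2$, with $C$ independent of $R$. Put
$$ Q_j^{R,\eps}m':=\E\big[L_j\,(\Psi^R_\eps)_*m'\big],\qquad\text{so that }Q_0^{R,\eps}=P^R_\eps . $$
The additional drift is bounded by $C/\eps$ and acts for time $\eps$. The proof of Lemma \ref{lem:flow} therefore shows that these operators are bounded on $L^1(\omega)$ and on $L^1(\omega^2)$, uniformly in $R$ and $\eps$.

For $\nu\in\cV$, the random variable $Y:=\pair{((\Psi^R_\eps)_*\nu)^{\otimes N}}{q}$ is nonnegative. Hence $(\E L_1Y)^2\le\E Y\cdot\E L_1^2Y$, which gives
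\begin{equation}\label{eq:logconvex}
\pair{Q^{R,\eps}_1m'}{q}^2\le e^{C/\eps}\,\pair{P^R_\eps m'}{q}\,\pair{Q^{R,\eps}_2m'}{q}
\end{equation}
for $m'=\nu^{\otimes N}$. By the Cauchy--Schwarz inequality for sums and by continuity, \eqref{eq:logconvex} holds for all $m'\in\cC$.

Take $m'=P_{t-\eps}m$. As $R\to\infty$, the right-hand side tends to $0$, because $\pair{P^R_\eps m'}{q}\to\pair{P_tm}{q}$. So we can choose $R(\eps)\to\infty$ such that $Q_\eps:=Q_1^{R(\eps),\eps}$ satisfies
$$ \pair{Q_\eps P_{t-\eps}m}{q}\to0\qquad(\eps\to0). $$
We have $P_{t-\eps}m\to P_tm$ in $X$, and the $Q_\eps$ are uniformly bounded. It thus remains to show that $Q_\eps m_0\to\psi_*m_0$ weakly in $X$ for every $m_0\in C_c(\R^{Nd})$.

Under the density $L_1$, the path $x_s:=\Psi^R_sx$ has drift $\eps^{-1}\big(u^R(s/\eps,x_s)-u^R(s/\eps,0)\big)$. The quadratic variation of its martingale part grows at rate at most $C|x_s|^\xi$. Since $u$ is Lipschitz and vanishes at the origin, Gronwall's lemma yields
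$$ \E\big[L_1|\Psi^R_\eps x-\psi(x)|\big]\le C\big(\|u^R-u\|_\infty+\sqrt\eps\,(1+|x|)\big). $$
So $Q_\eps m_0\to\psi_*m_0$ against Lipschitz test functions. Moreover, $|Q_\eps m_0|\le\|m_0\|_\infty$ by volume preservation, and $Q_\eps m_0$ is bounded in $L^1(\omega^2)$. The convergence therefore holds against every measurable function bounded by $C\omega$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:pos}]
Dilations map $\cV$ onto itself, so it suffices to treat $P_t$ in place of $T_\tau$. Suppose that $0\ne m\in\cC$, $q\in\cC^*$ and $\pair{P_tm}{q}=0$. We show that $q$ vanishes on $X_0$.

First, $m':=P_tm\ne0$. Indeed, $P_sm\in L^2$ for $s>0$, and $P_t$ is injective on $L^2$. So $m'=0$ would give $P_sm=0$ for all $s>0$, and hence $m=0$. By \eqref{eq:total}, there is $g\in\cV$ with $\pair{m'}{g^{\otimes N}}\ne0$.

Let $f\in\cV$, and let $B=[-n,n]^d$, $n\in\mathbb N$, contain the supports of $f$ and $g$. For small real $c$, the kernel $|B|^{-1}+cf(x)g(y)$ is doubly stochastic on $B$. Let $V_c$ act by this kernel on $B$ and as the identity outside $B$. By Lemma \ref{lem:rearrange}, $V_c$ is a weak operator limit in $L^2(\R^d)$ of operators $(\psi_j)_*$, where the $\psi_j$ are attainable and equal to the identity outside $B$.

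The tensor powers are uniformly bounded on $X$. They converge weakly in $X$ on products of bounded compactly supported functions, and hence on all of $X$. By Lemma \ref{lem:control},
$$ \pair{V_c^{\otimes N}m'}{q}=0\qquad\text{for all small }c. $$
The left-hand side is a polynomial in $c$, and its coefficient of $c^N$ is $\pair{m'}{g^{\otimes N}}\pair{f^{\otimes N}}{q}$. Thus $\pair{f^{\otimes N}}{q}=0$ for every $f\in\cV$, and \eqref{eq:total} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:K}]
For $0\ne\nu\in\cV$ and $\nu_\lambda:=\lambda^{-d}\nu(\cdot/\lambda)$,
$$ g_\lambda(\nu^{\otimes N})=\binom N2\iint\chi(x-y)\nu_\lambda(x)\nu_\lambda(y)\,dx\,dy\ \cdot\ \pair{\nu_\lambda^{\otimes(N-2)}}{F_{N-2}}. $$
The double integral is positive by \eqref{A}, since the entire function $\widehat{\nu_\lambda}$ is nonzero almost everywhere. The last factor is positive by assumption. So $0\ne g_\lambda\in\cC^*$.

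For $m\in X_0$, symmetry and $\int m\,dx_1=0$ give $g_\lambda(m)=\binom N2\pair{D_\lambda m'}{F_{N-2}}$, where
$$ m'(x_3,\dots,x_N):=\iint\big(\chi(\lambda(x_1-x_2))-\chi(0)\big)\,m(x)\,dx_1\,dx_2 . $$
This function lies in the space $X_0$ for $N-2$ variables. Since $\chi$ is even, $|\chi(x)-\chi(0)|\le C|x|^2$, and so $\|m'\|\le C\lambda^2\|m\|$. This proves the first bound.

For the second, Lemma \ref{lem:compact} and the boundedness of $F_{N-2}$ give
$$ |g_\lambda(T_1m)|\le C\|m\|\int\frac{|\chi(\lambda(x_1-x_2))|}{\omega(x)}\,dx\le C\lambda^{-d}\|m\|. $$
The two bounds control \eqref{eq:K} near $0$ and near $\infty$, respectively, locally uniformly in the stated strip.
\end{proof}

\appendix
\section*{Appendix}
\setcounter{section}{1}
\setcounter{theorem}{0}

Let $\Omega\subset\R^{Nd}$ be the set where $x_0:=0,x_1,\dots,x_N$ are distinct.

\begin{Lemma}\label{lem:core}
$C_c^\infty(\Omega)$ is a core for the form of $M_{N+1}$, and $P^R_t\to P_t$ strongly in $L^2(\R^{Nd})$ as $R\to\infty$. This holds for every $N\ge1$.
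\end{Lemma}

\begin{proof}
Let $\mathbf a_R$ be the block matrix $\frac12(a_R(x_i,x_j))_{i,j}$. For $R<\infty$ it is smooth with bounded derivatives, and the Dirichlet form $\cE_R$ of $P^R_t$ is the closure of $\int\nabla f\cdot\mathbf a_R\nabla f$ on $C_c^\infty$. By the Fourier representation, $\mathbf a_R$ increases to $\mathbf a_\infty$, locally uniformly. The monotone convergence theorem for closed forms \cite{Si} shows that $P^R_t$ converges strongly to the semigroup of the Dirichlet form $\cE:=\sup_R\cE_R$, defined wherever the supremum is finite. It suffices to prove that $C_c^\infty(\Omega)$ is a core for $\cE$.

By Theorem \ref{thm:Ha}, each $f$ in the domain of $\cE$ belongs to $H^1_{\rm loc}(\Omega)$, and $\cE(f)=\int_\Omega\nabla f\cdot\mathbf a_\infty\nabla f$. By truncation we may assume that $f$ is bounded. Multiplying $f$ by cutoffs $\eta\to1$ produces an error which tends to $0$ provided that $\int f^2\,\nabla\eta\cdot\mathbf a_\infty\nabla\eta\to0$.

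For a cutoff at radius $b\to\infty$, this integral is $O(b^{\xi-2})$. So we may assume that $f$ has bounded support. For a cutoff depending only on $x_i-x_j$ and removing $|x_i-x_j|\le\eps$, the quadratic form reduces to that of $\dd(x_i-x_j)$. The integral is then $O(\eps^{\xi-2+d})$, which tends to $0$ because $d\ge2$. So we may assume that $f$ has compact support in $\Omega$, and mollification finishes the proof.
\end{proof}

The last lemma is a version of a known density theorem, see \cite{BG}. We prove it because our fields must vanish at the origin.

\begin{Lemma}\label{lem:rearrange}
Let $B=[-n,n]^d$, $n\in\mathbb N$. Let $V$ act by a bounded doubly stochastic kernel on $B$ and as the identity outside $B$. Then $V$ is a weak operator limit in $L^2(\R^d)$ of operators $\psi_*$, with $\psi$ attainable and equal to the identity outside $B$.
\end{Lemma}

\begin{proof}
Take a box in $B$ whose interior does not contain $0$. In coordinates $(y_1,y_2,y')$ centered in the box, let $a_1,a_2$ be its half-widths in the first two directions. The function
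$$ H:=\big((y_1/a_1)^{2k}+(y_2/a_2)^{2k}\big)^{1/k} $$
is even and homogeneous of degree two. So all nontrivial orbits of $(-\partial_2H,\partial_1H,0)$ have the same period, and half a period maps $(y_1,y_2)$ to $(-y_1,-y_2)$. Multiply this field by a smooth cutoff which depends only on $(H,y')$ and is supported in $\{0<H<1\}$ and in the interior of the box. The field remains divergence free. For large $k$ and a suitable cutoff, we obtain an attainable map which agrees with the half-turn of the box outside a set of arbitrarily small measure. Hence the half-turn is a strong operator limit of attainable maps, and so is any composition of half-turns.

Divide $B$ into dyadic cubes of side $2^{-l}$. The origin is a vertex of this grid, so it is not interior to any cube or to the union of two adjacent cubes. A half-turn of such a union, followed by half-turns of its two cubes, exchanges the cubes by translation. We thus obtain all permutations of the cubes, for every $l$.

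The matrix of $V$ on the cubes of level $l$ is doubly stochastic. By Birkhoff's theorem, it is arbitrarily close to a convex combination of permutation matrices with dyadic weights. Such a combination is the level $l$ matrix of a permutation of finer cubes. As $l\to\infty$, these permutations converge to $V$ in the weak operator topology.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADM} G. Alsmeyer, E. Damek, S. Mentemeier. Precise tail index of fixed points of the two-sided smoothing transform. arXiv:1206.3970 (2012).

\bibitem{BGK} D. Bernard, K. Gaw\k{e}dzki, A. Kupiainen. Slow modes in passive advection. \emph{J. Stat. Phys.} 90 (1998), 519--569.

\bibitem{BG} Y. Brenier, W. Gangbo. $L^p$ approximation of maps by diffeomorphisms. \emph{Calc. Var. Partial Differential Equations} 16 (2003), 147--164.

\bibitem{BDGHU} D. Buraczewski, E. Damek, Y. Guivarc'h, A. Hulanicki, R. Urban. Tail-homogeneity of stationary measures for some multidimensional stochastic recursions. \emph{Probab. Theory Related Fields} 145 (2009), 385--420.

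\bibitem{CFKL} M. Chertkov, G. Falkovich, I. Kolokolov, V. Lebedev. Normal and anomalous scaling of the fourth-order correlation function of a randomly advected passive scalar. \emph{Phys. Rev. E} 52 (1995), 4924--4941.

\bibitem{Dr} T. D. Drivas. Mathematical theorems on turbulence. arXiv:2601.09619 (2026).

\bibitem{DGP} T. D. Drivas, L. Galeati, U. Pappalettera. Anomalous dissipation and regularization in isotropic Gaussian turbulence. Preprint (2025).

\bibitem{EN} K.-J. Engel, R. Nagel. \emph{One-Parameter Semigroups for Linear Evolution Equations}. Springer, 2000.

\bibitem{EX} G. L. Eyink, J. Xin. Self-similar decay in the Kraichnan model of a passive scalar. \emph{J. Stat. Phys.} 100 (2000), 679--741.

\bibitem{GW} T. Gallay, C. E. Wayne. Invariant manifolds and the long-time asymptotics of the Navier--Stokes and vorticity equations on $\R^2$. \emph{Arch. Ration. Mech. Anal.} 163 (2002), 209--258.

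\bibitem{GK} K. Gaw\k{e}dzki, A. Kupiainen. Anomalous scaling of the passive scalar. \emph{Phys. Rev. Lett.} 75 (1995), 3834--3837.

\bibitem{Ha} V. Hakulinen. Passive advection and the degenerate elliptic operators $M_n$. \emph{Comm. Math. Phys.} 235 (2003), 1--45.

\bibitem{Kr} R. H. Kraichnan. Small-scale structure of a scalar field convected by turbulence. \emph{Phys. Fluids} 11 (1968), 945--953.

\bibitem{KR} M. G. Krein, M. A. Rutman. Linear operators leaving invariant a cone in a Banach space. \emph{Uspekhi Mat. Nauk} 3 (1948), 3--95.

\bibitem{Ku} H. Kunita. \emph{Stochastic Flows and Stochastic Differential Equations}. Cambridge University Press, 1990.

\bibitem{KM} A. Kupiainen, P. Muratore-Ginanneschi. Scaling, renormalization and statistical conservation laws in the Kraichnan model of turbulent advection. \emph{J. Stat. Phys.} 126 (2007), 669--724.

\bibitem{LJR} Y. Le Jan, O. Raimond. Integration of Brownian vector fields. \emph{Ann. Probab.} 30 (2002), 826--873.

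\bibitem{PJ} P. A. Parrilo, A. Jadbabaie. Approximation of the joint spectral radius using sum of squares. \emph{Linear Algebra Appl.} 428 (2008), 2385--2402.

\bibitem{Ro} K. Rowan. On anomalous diffusion in the Kraichnan model and correlated-in-time variants. \emph{Arch. Ration. Mech. Anal.} 248 (2024).

\bibitem{SS} B. I. Shraiman, E. D. Siggia. Anomalous scaling of a passive scalar in turbulent flow. \emph{C. R. Acad. Sci. Paris} 321 (1995), 279--284.

\bibitem{Si} B. Simon. A canonical decomposition for quadratic forms with applications to monotone convergence theorems. \emph{J. Funct. Anal.} 28 (1978), 377--385.

\bibitem{SV} D. W. Stroock, S. R. S. Varadhan. On the support of diffusion processes with applications to the strong maximum principle. \emph{Proc. Sixth Berkeley Symp. Math. Statist. Probab.} III (1972), 333--359.

\bibitem{TM} S. Thalabard, A. A. Mailybaev. From zero-mode intermittency to hidden symmetry in random scalar advection. \emph{J. Stat. Phys.} 191 (2024).

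\bibitem{Wi} D. V. Widder. \emph{The Laplace Transform}. Princeton University Press, 1946.

\end{thebibliography}

\end{document}
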